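\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\IW}{\mathrm{IW}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}

\begin{center}
{\Large\bf Shadowing of shallow water models by exact\\[0.5ex]
interfacial gravity waves}
\end{center}
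\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the interface between two layers of ideal fluid in a two-dimensional periodic channel with a variable bottom and without surface tension. Kelvin--Helmholtz instabilities make the initial value problem ill-posed. For this reason, the known justification of shallow water models for smooth data assumes that the full model has a uniformly bounded solution. We construct such solutions. Take any smooth solution of the two-layer shallow water equations on $[0,T]$ which is hyperbolic and whose shear does not vanish, and any $M$. For all values of the shallowness parameter $\delta$ outside a set whose measure in $(0,\varepsilon)$ is $O(\varepsilon^M)$, the full model has a classical solution on the whole of $[0,T]$ with the same initial interface and with the same initial flux up to $O(\delta^M)$. This solution stays within $O(\delta^2)$ of the shallow water solution and, if $M\geq4N+2$, within $O(\delta^{4N+2})$ of any uniformly smooth solution of the Kakinuma model of order $N$ with the same data. Neither analyticity nor smallness of the data or of $T$ is required. If the shear vanishes somewhere, the same holds with a pressure of size $O(\delta^M)$ applied in an arbitrarily small neighborhood of its zero set.
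\end{abstract}

\section{Introduction}

We study two incompressible and inviscid fluids of constant densities that fill a channel in the $(x,z)$-plane, with the lighter fluid on top. The channel is closed by a flat lid $z=h_1$ and a bottom $z=-h_2+b(x)$, and the fluids meet along a graph $z=\zeta(t,x)$. The flow is irrotational in each layer and there is no surface tension. We call the Euler equations in this setting the \emph{full model}. When the ratio $\delta$ of depth to wavelength is small, the full model is usually replaced by an asymptotic one. The simplest is the two-layer shallow water system. It is the member $N=0$ of the hierarchy of Kakinuma models analyzed by V.~Duch\^ene and T.~Iguchi~\cite{DI1,DI2}.

The relation between these models and the fluids is problematic. The tangential velocity jumps across the interface, and we call this jump the \emph{shear}. Any nonzero shear destabilizes all wave numbers $|\xi|\geq C/\delta$, with a growth rate proportional to $|\xi|$. Hence the initial value problem for the full model is ill-posed in Sobolev spaces~\cite{ITT,KL}. Vortex sheets of nonvanishing strength are even known to be forced to be smooth or analytic~\cite{Lebeau,KL,Wu}. The shallow water system does not see these wave numbers. It is hyperbolic for moderate shear and has solutions for all smooth data in this range~\cite{Ovs,GLS,BR}. Duch\^ene and Iguchi observe in~\cite{DI2} that this puts in doubt the validity of every model for interfacial waves. Their error estimate~\cite[Theorem~3.9]{DI2} has to assume that the full model possesses a solution which is bounded uniformly in $\delta$.

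The basic question is therefore whether a smooth solution of a shallow water model is close to any motion of the two fluids at all. We show that, for periodic flows with nonvanishing shear, it is.

\paragraph{Comparison with earlier works}
Many two-layer models are known to be consistent with the full model; see J.~L.~Bona, D.~Lannes, and J.-C.~Saut~\cite{BLS}. In particular, the Kakinuma model of order $N$ is consistent up to $O(\delta^{4N+2})$, by~\cite{DI2}, which builds on T.~Iguchi~\cite{Iguchi}. Solutions of the full model have been obtained in three ways.

The first is to change the equations. D.~Lannes~\cite{Lannes2013} proved that a small surface tension restores well-posedness on the relevant time scales. Surface tension is, however, not expected to act between two layers of water.

The second is to take analytic data and apply a Cauchy--Kovalevskaya theorem, as C.~Sulem, P.-L.~Sulem, C.~Bardos, and U.~Frisch~\cite{SSBF} did for vortex sheets, and T.~Kano and T.~Nishida~\cite{KN} did for the shallow water limit of surface waves. The time interval is then limited by the radius of analyticity of the data. It is in general shorter than the life span of the model solution.

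The third is closest to ours. J.~Duchon and R.~Robert~\cite{DR} prescribed the initial position of a vortex sheet and chose its strength so as to remove the growing modes. T.~Beck, P.~Sosoe, and P.~Wong~\cite{BSW} extended this to two fluids under gravity, and T.~Milgrom and D.~M.~Ambrose~\cite{MA} imposed boundary conditions at two different times. These three works treat small perturbations of a flat sheet, for which the linearized operator has constant coefficients. See also S.~Wu~\cite{Wu} for short-time solutions with half of the data prescribed. In the shallow water regime the waves have large amplitude and the unstable frequencies recede to infinity as $\delta\to0$. The linearized operator is then of mixed type, and the frequency at which it changes type depends on $t$ and $x$.

For the related limit from a continuous stratification, T.~Fradin~\cite{Fradin} recently gave numerical evidence that Kelvin--Helmholtz instabilities rule out a justification of the two-layer shallow water system for general Sobolev data.

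\paragraph{Description of the results}
We work with flows that are periodic in $x$. Our first result says that an imperceptible correction of the initial velocity suppresses the instability for as long as the model solution lives.

\begin{theorem}[Shadowing]\label{I.shadow}
Consider a smooth solution of the two-layer shallow water system on $[0,T]$ which is hyperbolic and whose shear does not vanish, and let $M$ be arbitrary. For all $\delta$ outside a set whose measure in $(0,\varepsilon)$ is $O(\varepsilon^M)$, the full model has a classical solution on $[0,T]$ which stays within $O(\delta^2)$ of the given one. The two solutions have the same initial interface, and their initial fluxes differ by $O(\delta^M)$.
\end{theorem}

The same exact solutions justify all the higher order models at once.

\begin{theorem}[Higher order models]\label{I.higher}
If $M\geq4N+2$, the solutions of Theorem~\ref{I.shadow} stay within $O(\delta^{4N+2})$ of any uniformly smooth solution of the Kakinuma model of order $N$ with the same initial data.
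\end{theorem}

The hypothesis on the shear says that Kelvin--Helmholtz instabilities are present at every point. Without it we obtain the following.

\begin{theorem}[General shear]\label{I.general}
If the shear vanishes somewhere, both theorems remain true provided that a pressure of size $O(\delta^M)$ may be applied to the interface in an arbitrarily small, fixed neighborhood of the zero set of the shear.
\end{theorem}

\begin{remark}
The precise statements are Theorems~\ref{T.shadow}, \ref{T.higher}, and~\ref{T.general}. Over a flat bottom every small $\delta$ is allowed if the period is slightly adjusted; see Corollary~\ref{C.flat}. We do not know whether the exceptional set can be removed at a fixed period, nor whether the pressure in Theorem~\ref{I.general} can be dispensed with. We do not treat two horizontal dimensions, or flows at rest at infinity as in~\cite{DI2}.
\end{remark}

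\paragraph{Structures of the full model}
We write the full model as one second order equation for a function $Z$ such that $\partial_xZ$ is the interface and $-\partial_tZ$ is the flux in the lower layer. The linearized operator is then exactly
\begin{equation}\label{I.lin}
\sum_{\ell=1,2}\rho_\ell\,(\partial_t+u_\ell\partial_x)^*K_\ell\,(\partial_t+u_\ell\partial_x)+\partial_x(a\,\partial_x\,\cdot\,),
\qquad a=1+O(\delta^2).
\end{equation}
Here $u_\ell$ is the horizontal velocity of the layer $\ell$ at the interface. The positive operator $K_\ell$ behaves like $\delta D\coth(\delta H_\ell D)$, where $H_\ell$ is the depth of the layer. The operator~\eqref{I.lin} is hyperbolic at low frequencies. If $u_1\neq u_2$, it is elliptic in $(t,x)$ at high frequencies, and this ellipticity is the Kelvin--Helmholtz instability. We accordingly prescribe $Z$ at two times, as in Hamilton's principle, and obtain a self-adjoint Fredholm problem.

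This problem has of the order of $\delta^{-2}$ eigenvalues of the wrong sign, and so it may be resonant. The key point is that $K_\ell$ increases with $\delta$. We show that this forces every eigenvalue to pass through resonance in the same direction and at a speed bounded from below. Hence, for most $\delta$, the inverse is bounded by a fixed power of $\delta^{-1}$, although the initial value problem amplifies errors by at least $e^{cT/\delta}$. A formal solution of high order can then be corrected into an exact one.

The idea of combining very accurate approximate solutions with the motion of eigenvalues in the small parameter comes from the work of A.~Malchiodi and M.~Montenegro~\cite{MalMon} on singularly perturbed elliptic problems; see also~\cite{MahMal}. Polynomial resolvent bounds for most frequencies appear in scattering theory in~\cite{LSW}. In our problem the derivative of an eigenvalue has no evident sign at low frequencies. We use the hyperbolicity of the shallow water system to exclude resonances there.

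\paragraph{Outline}
Section~\ref{S.eq} introduces the equations, and Section~\ref{S.main} states the results. Section~\ref{S.layer} collects uniform elliptic estimates in one layer. In Section~\ref{S.approx} we build formal solutions and compare them with the Kakinuma model. Section~\ref{S.linear}, the core of the paper, inverts the linearized operator. Section~\ref{S.proof} completes the proofs.

\paragraph{Notation}
We put $\T=\R/2\pi\mathbf{Z}$, $\mu=\delta^2$, $D=-i\partial_x$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The subscripts $t,x,z,s$ denote derivatives, and $(\cdot,\cdot)$ is the pairing of $L^2(\T)$. A family of functions is $O(\mu^\nu)$ \emph{in $C^\infty$} if each of its $C^k$ norms is $O(\mu^\nu)$. Constants $c,C>0$, and those implicit in $\lesssim$ and $\simeq$, do not depend on $\mu$. For a bounded interval $I$, an integer $m\geq0$, and $r\in\R$, the space $X^{m,r}$ is defined by the norm
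\[
\|f\|_{X^{m,r}}=\sum_{i=0}^m\|\partial_t^if\|_{L^2(I;H^{m-i+r}(\T))}.
\]

\section{The basic equations and the models}\label{S.eq}

\subsection{The full model}
We use the dimensionless variables of~\cite{DI2}. We fix positive constants $\rho_1,\rho_2,h_1,h_2$ and functions $b\in C^\infty(\T)$ and $Q\in C^\infty(\R)$. The upper layer is $\Omega_1=\{\zeta<z<h_1\}$ and the lower layer is $\Omega_2=\{-h_2+b<z<\zeta\}$. For $\ell=1,2$, the velocity potentials satisfy
\begin{equation}\label{full}
\begin{cases}
\partial_x^2\Phi_\ell+\mu^{-1}\partial_z^2\Phi_\ell=0&\text{in }\Omega_\ell,\\
\partial_z\Phi_1=0&\text{on }z=h_1,\\
b_x\partial_x\Phi_2-\mu^{-1}\partial_z\Phi_2=0&\text{on }z=-h_2+b,\\
\zeta_t+\zeta_x\partial_x\Phi_\ell-\mu^{-1}\partial_z\Phi_\ell=0&\text{on }z=\zeta,\\
\rho_1\mathcal{B}(\Phi_1)-\rho_2\mathcal{B}(\Phi_2)-\zeta=\fp&\text{on }z=\zeta,
\end{cases}
\end{equation}
where $\mathcal{B}(\Phi)=\Phi_t+\frac12\Phi_x^2+\frac12\mu^{-1}\Phi_z^2$. The function $\fp$ is the jump of the pressure across the interface. \emph{The full model is~\eqref{full} with $\fp=0$.}

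We require $\zeta$ and the velocity fields to be $2\pi$-periodic in $x$. The potentials may grow linearly in $x$, so currents are allowed. The mean of $\zeta$ is conserved, and we normalize it to zero. Let $q_\ell$ be the integral of $\partial_x\Phi_\ell$ across the layer $\ell$. By the kinematic conditions, $q_1+q_2$ does not depend on $x$. On the line this total flux is fixed by the behavior at infinity. In the periodic channel we prescribe it:
\begin{equation}\label{flux}
q_1+q_2=Q(t).
\end{equation}
The choice $Q=0$ gives exchange flows.

\subsection{A scalar formulation}
We reflect the upper layer by $z\mapsto-z$, so that both layers take the form $\{w_\ell<z<\eta_\ell\}$ with
\[
\sigma_1=-1,\quad\sigma_2=1,\qquad \eta_\ell=\sigma_\ell\zeta,\qquad w_1=-h_1,\quad w_2=-h_2+b,\qquad H_\ell=\eta_\ell-w_\ell.
\]
Consider one such layer and drop the index. Its stream function is the periodic solution of
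\begin{equation}\label{stream}
\psi_{zz}+\mu\psi_{xx}=0\quad\text{in }\{w<z<\eta\},\qquad\psi|_{z=w}=0,\qquad\psi|_{z=\eta}=q.
\end{equation}
The potential is recovered from $\Phi_x=\psi_z$ and $\Phi_z=-\mu\psi_x$. We put
\[
u=\psi_z|_{z=\eta},\qquad W=-\psi_x|_{z=\eta},\qquad V=K(\eta)q:=u+\mu\eta_xW.
\]
Thus $V=\phi_x$, where $\phi=\Phi|_{z=\eta}$. Since $q_x=\eta_xu-W$, the kinematic condition reads $\eta_t+q_x=0$, and
\begin{equation}\label{uW}
W=\frac{\eta_xV-q_x}{1+\mu\eta_x^2},\qquad u=V-\mu\eta_xW.
\end{equation}
The chain rule gives $\mathcal{B}(\Phi)|_{z=\eta}=\phi_t+B$, where
\begin{equation}\label{defB}
B=\frac12V^2-\frac\mu2\,\frac{(\eta_xV-q_x)^2}{1+\mu\eta_x^2}.
\end{equation}

As $\zeta_t+\partial_xq_2=0$ and $\zeta$ has mean zero, there is a function $Z(t,x)$, periodic in $x$, such that
\begin{equation}\label{defZ}
\zeta=Z_x,\qquad q_2=-Z_t,\qquad q_1=Q+Z_t.
\end{equation}
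Differentiating the last equation of~\eqref{full} along the interface, we obtain
\begin{equation}\label{scalar}
F_\mu(Z)+\fp_x=0,\qquad F_\mu(Z):=\sum_{\ell=1,2}\sigma_\ell\rho_\ell(\partial_tV_\ell+\partial_xB_\ell)+Z_{xx}.
\end{equation}
Conversely, a solution of~\eqref{scalar} with $H_1,H_2>0$ determines the potentials up to functions of $t$. These functions can be chosen so that~\eqref{full} and~\eqref{flux} hold. From now on we identify a flow with its function $Z$, and we write $q=q_2$ in the statements of the results.

\subsection{The shallow water equations and the Kakinuma model}
For $\mu=0$ we have $V_\ell=u_\ell=q_\ell/H_\ell$ and $B_\ell=\frac12u_\ell^2$. The equation $F_0(Z)=0$ is the two-layer shallow water system
\begin{equation}\label{SW}
\begin{cases}
\zeta_t+(H_2u_2)_x=0,\qquad H_1u_1+H_2u_2=Q,\\
(\rho_2u_2-\rho_1u_1)_t+\bigl(\frac12\rho_2u_2^2-\frac12\rho_1u_1^2+\zeta\bigr)_x=0.
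\end{cases}
\end{equation}
It is a quasilinear second order equation for $Z$, with principal symbol $\sum_\ell\rho_\ell H_\ell^{-1}(\tau+u_\ell\xi)^2-\xi^2$. It is strictly hyperbolic when
\begin{equation}\label{hyp}
H_1>0,\qquad H_2>0,\qquad\frac{\rho_1\rho_2(u_2-u_1)^2}{\rho_1H_2+\rho_2H_1}<1.
\end{equation}
These are the non-cavitation and stability conditions of~\cite{DI2} for $N=0$.

For $N\geq0$, let $\mathcal{V}_1$ be the space of even polynomials in $z-w_1$ of degree at most $2N$. Let $\mathcal{V}_2$ be the space of all polynomials in $z-w_2$ of degree at most $2N$. If $b=0$, one may instead keep only the even ones. These are the choices (H2) and (H1) of~\cite{DI2}, respectively. In the \emph{Kakinuma model of order $N$} one requires that $\Phi_\ell(t,x,\cdot)\in\mathcal{V}_\ell$. The first four equations of~\eqref{full} are replaced by
\begin{equation}\label{Kakinuma}
\int_\T\int_{w_\ell}^{\eta_\ell}\bigl(\partial_x\Phi_\ell\,\Psi_x+\mu^{-1}\partial_z\Phi_\ell\,\Psi_z\bigr)\dd z\dd x=(\partial_t\eta_\ell,\Psi|_{z=\eta_\ell})
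\end{equation}
for all smooth periodic $\Psi$ with $\Psi(x,\cdot)\in\mathcal{V}_\ell$. The last equation of~\eqref{full}, with $\fp=0$, and the condition~\eqref{flux} are kept. Taking $\Psi$ independent of $z$ gives $\partial_t\eta_\ell+\partial_xq_\ell=0$. Hence a solution of the Kakinuma model also has a function $Z$ as in~\eqref{defZ}.

\section{Statements of the main results}\label{S.main}

Throughout the paper, $T>0$ is arbitrary and $Z^\SW\in C^\infty([0,T]\times\T)$ is a solution of~\eqref{SW} which satisfies~\eqref{hyp} on $[0,T]\times\T$. The norms $\|\cdot\|_{C^k}$ are taken on $[0,T]\times\T$ unless stated otherwise.

\begin{theorem}\label{T.shadow}
Assume that
\begin{equation}\label{shear}
u_1^\SW\neq u_2^\SW\qquad\text{everywhere in }[0,T]\times\T.
\end{equation}
For any integers $k,M\geq2$ there are constants $\delta_0,C>0$ and a measurable set $\mathcal{G}\subset(0,\delta_0)$ satisfying
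\begin{equation}\label{measure}
|(0,\varepsilon)\setminus\mathcal{G}|\leq C\varepsilon^M\qquad\text{for }0<\varepsilon\leq\delta_0,
\end{equation}
with the following property. For every $\delta\in\mathcal{G}$, the full model~\eqref{full}--\eqref{flux} with $\fp=0$ has a solution on $[0,T]$ whose interface and velocity fields are of class $C^k$, such that
\begin{gather}
\zeta^\IW|_{t=0}=\zeta^\SW|_{t=0},\qquad\|(q^\IW-q^\SW)|_{t=0}\|_{C^k(\T)}\leq C\delta^M,\label{data}\\
\|\zeta^\IW-\zeta^\SW\|_{C^k}+\|q^\IW-q^\SW\|_{C^k}\leq C\delta^2.\label{errSW}
\end{gather}
\end{theorem}

Let $\nu>0$. We say that a family $\tilde Z$, indexed by small $\mu>0$, is \emph{consistent of order $\nu$} if the following three conditions hold:
\begin{itemize}
\item[(a)] it is bounded in $C^\infty([0,T]\times\T)$ and its depths are bounded from below by a positive constant;
\item[(b)] $\tilde Z=Z^\SW$ and $\tilde Z_t=Z^\SW_t$ at $t=0$;
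\item[(c)] $F_\mu(\tilde Z)=O(\mu^\nu)$ in $C^\infty$.
\end{itemize}

\begin{theorem}\label{T.higher}
The solutions of Theorem~\ref{T.shadow} can be chosen so that, for every family which is consistent of order $\nu\leq M/2$, there is a constant $C'$ with
\begin{equation}\label{errK}
\|\zeta^\IW-\tilde\zeta\|_{C^k}+\|q^\IW-\tilde q\|_{C^k}\leq C'\delta^{2\nu}\qquad\text{for small }\delta\in\mathcal{G}.
\end{equation}
A family of solutions of the Kakinuma model of order $N$ which satisfies {\rm(a)} and {\rm(b)}, and for which $\nabla_{x,z}\Phi_1$ and $\nabla_{x,z}\Phi_2$ are bounded in $C^\infty$, is consistent of order $2N+1$. For such a family the error in~\eqref{errK} is thus $O(\delta^{4N+2})$ as soon as $M\geq4N+2$.
\end{theorem}

The hypotheses of this theorem concern only the model solution. On the line, uniform Sobolev bounds for the Kakinuma model are proved in~\cite[Theorem~3.1]{DI2} under a stability condition that depends on $N$. We do not reprove their periodic counterpart here.

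\begin{theorem}\label{T.general}
Do not assume~\eqref{shear}, and let $\mathcal{O}$ be any relatively open subset of $[0,T]\times\T$ which contains $\{u_1^\SW=u_2^\SW\}$. Then the conclusions of Theorems~\ref{T.shadow} and~\ref{T.higher} hold for solutions of~\eqref{full}--\eqref{flux} with a pressure jump $\fp$ such that
\[
\operatorname{supp}\fp\subset\mathcal{O},\qquad\|\fp\|_{C^k}\leq C\delta^M.
\]
\end{theorem}

Under~\eqref{shear} one can take $\mathcal{O}=\emptyset$, so Theorem~\ref{T.general} contains the two preceding ones.

\begin{corollary}\label{C.flat}
Assume~\eqref{shear}, $b=0$, $Q$ constant, and $M\geq3$. For \emph{every} sufficiently small $\delta$ there are $\lambda\in[1-C\delta^{M-1},1]$ and a solution of the full model on $[0,T]$ with period $2\pi/\lambda$ which satisfies~\eqref{errSW}, and~\eqref{errK} for $2\nu\leq M-1$, on every fixed compact subset of $[0,T]\times\R$.
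\end{corollary}

\begin{remark}
Let $b=0$, let $Q$ be constant, and let the initial data be uniformly close to a constant state satisfying~\eqref{hyp} and~\eqref{shear}. The Riemann invariants of~\eqref{SW} are transported, so both conditions persist while the solution is smooth. Then $T$ can be any time before the first shock. This time is arbitrarily large for small waves.
\end{remark}

\begin{remark}
Around such a constant state, a mode $e^{i(\xi x-\omega t)}$ of the full model satisfies
\[
\sum_{\ell=1,2}\rho_\ell\,\delta\xi\coth(\delta H_\ell\xi)\,(\omega-u_\ell\xi)^2=\xi^2.
\]
Therefore $|\operatorname{Im}\omega|\simeq|\xi|$ for $|\xi|\geq C/\delta$. Already for the linearized equations, smooth data cannot be prescribed in full. This is the reason for the correction of the flux in~\eqref{data}. The solutions we construct are not claimed to be stable.
\end{remark}

\section{Elliptic estimates in a single layer}\label{S.layer}

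Let $I$ be a bounded interval, and let $\eta\in C^\infty(\bar I\times\T)$ and $w\in C^\infty(\T)$ satisfy $H=\eta-w\geq c>0$. Let $\mu\in(0,1]$. The constants in this section depend only on $I$, on $c$, and on bounds for finitely many derivatives of the given smooth functions. The estimates are of a standard type; compare~\cite{LannesBook}.

We map $S=\T\times(0,1)$ onto the layer by $z=\theta(t,x,s):=w+sH$, and we use the same letter for a function and for its pull-back. Put
\[
\nabla_\delta=(\delta\partial_x,\partial_s),\qquad
A=A(\theta)=\begin{pmatrix}\theta_s&-\delta\theta_x\\-\delta\theta_x&(1+\delta^2\theta_x^2)/\theta_s\end{pmatrix}.
\]
This matrix is uniformly bounded and uniformly positive definite. The equation in~\eqref{stream} becomes $\nabla_\delta\cdot A\nabla_\delta\psi=0$. By Green's formula,
\begin{equation}\label{weakK}
(Kq,p)=\int_SA\nabla_\delta\psi\cdot\nabla_\delta\varphi
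\end{equation}
for every $\varphi\in H^1(S)$ with $\varphi|_{s=0}=0$ and $\varphi|_{s=1}=p$.

\begin{lemma}\label{L.elliptic}
Let $m\geq0$ be an integer. The solution of $\nabla_\delta\cdot A\nabla_\delta\varphi=\nabla_\delta\cdot G$ which vanishes on $s=0$ and $s=1$ satisfies
\[
\|\varphi\|_{H^m(I\times S)}+\|\nabla_\delta\varphi\|_{H^m(I\times S)}\leq C\|G\|_{H^m(I\times S)}.
\]
The same estimate holds in $H^m(S)$ at each fixed time.
\end{lemma}

\begin{proof}
Testing with $\varphi$ gives $\|\nabla_\delta\varphi\|_{L^2}\lesssim\|G\|_{L^2}$. The derivatives $\partial_t$ and $\partial_x$ preserve the boundary conditions, and their commutators with $A$ can be put into $G$. This bounds all tangential derivatives of $\nabla_\delta\varphi$ up to order $m$. Next, $\partial_s(\delta\varphi_x)=\delta\partial_x\varphi_s$. The equation expresses $\varphi_{ss}$, with bounded smooth coefficients, through $\nabla_\delta\varphi$, $\partial_x\nabla_\delta\varphi$, and $\nabla_\delta\cdot G$. An induction on the number of $s$-derivatives completes the estimate of $\nabla_\delta\varphi$. Finally, $\varphi=\int_0^s\varphi_s$.
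\end{proof}

Any source term $f$ can be written as $\partial_s\int_0^sf$, so the lemma applies to it as well.

In the physical variables, define $\psi_0[q]=q(z-w)/H$, and let $\psi_j[q]$ for $j\geq1$ be the solution of
\[
\partial_z^2\psi_j=-\partial_x^2\psi_{j-1},\qquad\psi_j|_{z=w}=\psi_j|_{z=\eta}=0.
\]
Then $\psi_j[q]$ is a polynomial in $z-w$ of degree at most $2j+1$, and it is odd if $w$ is constant. Its coefficients are linear differential operators of order at most $2j$ applied to $q$. The coefficients of these operators are smooth functions of $H>0$ and of finitely many $x$-derivatives of $\eta$ and $w$.

\begin{lemma}\label{L.expansion}
{\rm(i)} For $J\geq1$ and $m\geq0$,
\[
\Bigl\|\psi-\sum_{j<J}\mu^j\psi_j[q]\Bigr\|_{H^m(I\times S)}\leq C\mu^J\|q\|_{H^{m+2J}(I\times\T)},
\]
and likewise at each fixed time.

{\rm(ii)} If $\eta$ and $q$ are smooth functions of $(t,x,\mu)\in\bar I\times\T\times[0,\mu_0]$, then so are $u$, $W$, and $V$. At $\mu=0$ we have $u=V=q/H$.
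\end{lemma}

\begin{proof}
The remainder $R$ in (i) vanishes on both boundaries and satisfies $R_{zz}+\mu R_{xx}=-\mu^J\partial_x^2\psi_{J-1}$, so Lemma~\ref{L.elliptic} applies. For (ii), note that the coefficients of $\nabla_\delta\cdot A\nabla_\delta$ are smooth in $\mu\in[0,\mu_0]$. Differentiate the problem in $\mu$ and apply Lemma~\ref{L.elliptic} inductively. Each $\partial_\mu^i\psi$ is then bounded in each $H^m(I\times S)$, uniformly for $\mu\in(0,\mu_0]$. Hence $\psi$ extends smoothly to $\mu=0$, where it equals $\psi_0$ by (i).
\end{proof}

Let $\fh$ be the space $H^{1/2}(\T)$ with the norm $|q|_\delta=\|\langle\delta D\rangle^{1/2}q\|_{L^2}$, and let $\fh'$ be its dual. We have
\begin{equation}\label{norms}
\delta^{1/2}\|q\|_{H^{1/2}}\leq|q|_\delta\leq\|q\|_{H^{1/2}}.
\end{equation}
Multiplication by a smooth function is bounded on $\fh$ uniformly in $\delta$, by interpolation between the norms $\|q\|_{L^2}$ and $\|\langle\delta D\rangle q\|_{L^2}$.

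\begin{lemma}\label{L.K}
{\rm(i)} $K$ is symmetric, and $(Kq,q)\simeq\|\nabla_\delta\psi\|_{L^2(S)}^2\simeq|q|_\delta^2$.

{\rm(ii)} Each iterated commutator of $K$ with $\partial_t$ and $\partial_x$ is bounded from $\fh$ to $\fh'$, uniformly in $t$ and $\mu$.

{\rm(iii)} If $\eta$ is smooth in $(t,x,\mu)\in\bar I\times\T\times[0,\mu_0]$, then $K\colon H^{1/2}\to H^{-1/2}$ is smooth in $\mu\in(0,\mu_0]$, and its total derivative satisfies
\begin{equation}\label{monotoneK}
((\partial_\mu K)q,q)\geq c\|\psi_x\|_{L^2(S)}^2-C|q|_\delta^2,
\end{equation}
where $\psi_x$ is the derivative at fixed $s$.
\end{lemma}

\begin{proof}
By~\eqref{weakK}, $(Kq,q)$ is the minimum of $\int_SA\nabla_\delta\varphi\cdot\nabla_\delta\varphi$ over all $\varphi$ with the traces $0$ and $q$. It is therefore comparable to the same minimum for $A=\mathrm{Id}$, for which $K=\delta D\coth(\delta D)$. This proves (i).

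By the Lax--Milgram theorem and Neumann series, $K\colon\fh\to\fh'$ depends analytically on $A\in L^\infty(S)$. The bounds on its differentials involve only the ellipticity constants. Conjugating $K$ by the translation $x\mapsto x+y$ amounts to translating $A$. The map $(t,y)\mapsto A(t,\cdot+y,\cdot)$ is smooth into $L^\infty(S)$, with uniform bounds, and (ii) follows.

The smoothness in (iii) is obtained in the same way. We have
\[
(Kq,q)=\int_S\Bigl(\frac{\psi_s^2}{\theta_s}+\mu\,\theta_s\Bigl(\psi_x-\frac{\theta_x}{\theta_s}\psi_s\Bigr)^2\Bigr).
\]
Since $\psi$ is a minimizer, its variation does not contribute to the derivative in $\mu$. The variation of $\theta$ contributes $O(\|\nabla_\delta\psi\|_{L^2}^2)$. The explicit factor $\mu$ contributes $\int_S\theta_s(\psi_x-\theta_x\psi_s/\theta_s)^2\geq c\|\psi_x\|_{L^2}^2-C\|\psi_s\|_{L^2}^2$. Together with (i), this gives~\eqref{monotoneK}.
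\end{proof}

We next let the interface vary in a space of finite regularity.

\begin{lemma}\label{L.analytic}
Let $m\geq3$ and $q\in C^\infty(\bar I\times\T)$. There are $r_0,C>0$, independent of $\mu$, such that the map
\[
(\dot\eta,\dot q)\longmapsto(V,B)(\eta+\dot\eta,q+\dot q)
\]
extends holomorphically to the ball of radius $r_0$ in the complexification of $(X^{m,1/2})^2$, with values in $(X^{m,-1/2})^2$ bounded by $C$. Its differential at the origin is
\begin{equation}\label{shape}
\dot V=K(\dot q-u\dot\eta)+\mu(W\dot\eta)_x,\qquad\dot B=u\dot V-\mu W(u\dot\eta_x-\dot q_x).
\end{equation}
\end{lemma}

\begin{proof}
Put $Ep=s\,e^{(s-1)|D|}p$. The operator $E$ commutes with $\partial_t$ and $\partial_x$ and maps $H^{1/2}(\T)$ to $H^1(S)$. Moreover,
\[
\|\nabla_{x,s}Ep\|_{H^m(I\times S)}\lesssim\|p\|_{X^{m,1/2}}.
\]
We flatten the perturbed layer by $\theta+E\dot\eta$. Since $H^m(I\times S)$ is a Banach algebra, $A':=A(\theta+E\dot\eta)-A(\theta)$ is a holomorphic function of small $\dot\eta$ with values in this algebra, and its norm is $O(\|\dot\eta\|_{X^{m,1/2}})$. The stream function is $\psi=E(q+\dot q)+\varphi$, where $\varphi$ vanishes on $s=0,1$ and
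\[
\nabla_\delta\cdot A\nabla_\delta\varphi=-\nabla_\delta\cdot\bigl((A+A')\nabla_\delta E(q+\dot q)+A'\nabla_\delta\varphi\bigr).
\]
By Lemma~\ref{L.elliptic} and a Neumann series, $\nabla_\delta\psi\in H^m(I\times S)$ is holomorphic and bounded on a ball whose radius does not depend on $\mu$. For $i+j\leq m$, formula~\eqref{weakK} gives
\[
(\partial_t^i\partial_x^jV,p)=\int_S\partial_t^i\partial_x^j\bigl((A+A')\nabla_\delta\psi\bigr)\cdot\nabla_\delta Ep.
\]
This proves the assertion on $V$.

By~\eqref{defB}, the assertion on $B$ follows once we know that $X^{m,-1/2}$ is an algebra. After an extension in time, its norm is the $L^2$ norm of the Fourier transform with the weight $\varpi(\tau,\xi)=\langle(\tau,\xi)\rangle^m\langle\xi\rangle^{-1/2}$. By Peetre's inequality,
\[
\varpi(\tau+\tau',\xi+\xi')\lesssim\varpi(\tau,\xi)\langle\xi'\rangle^{1/2}+\varpi(\tau',\xi')\langle\xi\rangle^{1/2}.
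\]
Moreover $\langle\xi\rangle^{1/2}/\varpi\in L^2(\R\times\mathbf{Z})$ for $m\geq3$. Young's inequality now gives the algebra property.

By density, it suffices to prove~\eqref{shape} for smooth $\dot\eta$ and $\dot q$. In the physical variables, the variation of $\psi$ solves~\eqref{stream} with the boundary value $\dot q-u\dot\eta$. Varying $V=(\psi_z-\mu\eta_x\psi_x)|_{z=\eta}$, we find
\[
\dot V=K(\dot q-u\dot\eta)+\bigl(\dot\eta(\psi_{zz}-\mu\eta_x\psi_{xz})-\mu\dot\eta_x\psi_x\bigr)\big|_{z=\eta}.
\]
Since $\psi_{zz}=-\mu\psi_{xx}$, the last term equals $\mu(W\dot\eta)_x$. Finally, \eqref{defB} and~\eqref{uW} give
\[
\dot B=V\dot V-\mu W(\dot\eta_xV+\eta_x\dot V-\dot q_x)+\mu^2W^2\eta_x\dot\eta_x=u\dot V-\mu W(u\dot\eta_x-\dot q_x).\qedhere
\]
\end{proof}

\section{Formal solutions and consistency of the Kakinuma model}\label{S.approx}

\subsection{Formal solutions}
By the local theory of quasilinear hyperbolic equations, $Z^\SW$ extends to a smooth solution on $[0,T_1]\times\T$ satisfying~\eqref{hyp}, for some $T_1>T$. By Lemma~\ref{L.expansion}(i), for every $J\geq1$,
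\begin{equation}\label{expF}
F_\mu(Z)=F_0(Z)+\sum_{1\leq j<J}\mu^jF^{(j)}(Z)+O(\mu^J)\qquad\text{in }C^\infty.
\end{equation}
This holds uniformly for $Z$ in bounded subsets of $C^\infty$ on which the depths are bounded from below. Each $F^{(j)}(Z)$ is a smooth function of $t$, $x$, and finitely many derivatives of $Z$, defined on the convex set where $H_1,H_2>0$.

\begin{proposition}\label{P.formal}
For every $J\geq1$ there are $Z_1,\dots,Z_{J-1}\in C^\infty([0,T_1]\times\T)$, with zero Cauchy data at $t=0$, such that
\begin{equation}\label{Zmu}
Z^\mu:=Z^\SW+\sum_{1\leq j<J}\mu^jZ_j
\end{equation}
satisfies $F_\mu(Z^\mu)=O(\mu^J)$ in $C^\infty([0,T_1]\times\T)$. If $\tilde Z$ is consistent of order $\nu\leq J$, then $\tilde Z-Z^\mu=O(\mu^\nu)$ in $C^\infty([0,T]\times\T)$.
\end{proposition}

\begin{proof}
Insert~\eqref{Zmu} into~\eqref{expF}. The coefficient of $\mu^j$ is $F_0'(Z^\SW)Z_j$ plus a smooth function determined by $Z^\SW,Z_1,\dots,Z_{j-1}$. The linear operator $F_0'(Z^\SW)$ is strictly hyperbolic, so we can solve successively for the $Z_j$ on all of $[0,T_1]$.

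Now put $Y=\tilde Z-Z^\mu$, which has zero Cauchy data. Since $F_0$ is quasilinear, $F_0(\tilde Z)-F_0(Z^\mu)$ is a linear second order operator applied to $Y$. We may take its principal part to be that of $F_0$ at $Z^\mu$, and its coefficients are bounded in $C^\infty$. For small $\mu$ it is uniformly strictly hyperbolic. By~\eqref{expF},
\[
F_0(\tilde Z)-F_0(Z^\mu)=-\sum_{1\leq j<J}\mu^j\bigl(F^{(j)}(\tilde Z)-F^{(j)}(Z^\mu)\bigr)+O(\mu^\nu).
\]
If $Y=O(\mu^i)$ in $C^\infty$, the right-hand side is $O(\mu^{\min\{i+1,\nu\}})$ in $C^\infty$. By the energy estimates, so is $Y$. Starting from $i=0$, we reach $\nu$ in finitely many steps.
\end{proof}

\subsection{Consistency of the Kakinuma model}
The next result is proved on the line in~\cite[Theorem~3.5]{DI2}, on the basis of~\cite{Iguchi}. We need it for periodic flows with currents, and we give a direct proof using the stream function.

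\begin{proposition}\label{P.Kakinuma}
Let $\tilde Z$ be a family of solutions of the Kakinuma model of order $N$ with the bounds stated in Theorem~\ref{T.higher}. Then $F_\mu(\tilde Z)=O(\mu^{2N+1})$ in $C^\infty$.
\end{proposition}

\begin{proof}
Fix a layer and work in the physical variables. Let $\Phi$ be the Kakinuma potential, and put
\[
\phi=\Phi|_{z=\eta},\qquad\tilde V=\phi_x,\qquad\tilde\psi=\int_w^z\Phi_x\dd z,\qquad q=\tilde\psi|_{z=\eta}.
\]
Let $\cP_j$ be the space of polynomials in $z-w$ of degree at most $2j-1$, with $\cP_0=\{0\}$. When $\mathcal{V}$ consists of even polynomials, we keep only the odd ones in $\cP_j$. Then $\cP_N=\partial_z\mathcal{V}$, and $\partial_x$ preserves functions with values in $\cP_j$. Let $\Pi$ be the orthogonal projection of $L^2(w,\eta)$ onto $\cP_N$.

We shall use the following form of Stokes' formula. If $f$ is periodic and vanishes on $z=w$, and $\Psi$ has a periodic gradient, then
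\begin{equation}\label{Stokes}
\iint(f_z\Psi_x-f_x\Psi_z)=\bigl(f|_{z=\eta},(\Psi|_{z=\eta})_x\bigr).
\end{equation}
Take $f=\tilde\psi$ and subtract~\eqref{Stokes} from~\eqref{Kakinuma}, using $\eta_t=-q_x$. We get $\iint(\mu^{-1}\Phi_z+\tilde\psi_x)\Psi_z=0$ for all admissible $\Psi$. Hence
\begin{equation}\label{projected}
\Phi_z=-\mu\Pi\tilde\psi_x,\qquad\tilde\psi_{zz}=-\mu\,\partial_x\Pi\tilde\psi_x.
\end{equation}

\emph{Step 1: the defect $\fr:=(1-\Pi)\tilde\psi_x$ is $O(\mu^N)$ in $C^\infty$.}
We claim that, for $0\leq j\leq N$, the function $\tilde\psi$ is the sum of a function with values in $\cP_j$, bounded in $C^\infty$, and of a term $O(\mu^j)$ in $C^\infty$. This is clear for $j=0$. Suppose that it holds for some $j<N$. Then $\partial_x\Pi\tilde\psi_x$ has the same form, because $\Pi$ is the identity on $\cP_j$. Integrating the second equation of~\eqref{projected} twice from $z=w$ gives the claim for $j+1$. The case $j=N$ gives the bound on $\fr$.

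\emph{Step 2: $\tilde V-Kq=O(\mu^{2N+1})$ in $C^\infty$.}
Fix $t$ and $p\in C^\infty(\T)$, and let $f$ solve~\eqref{stream} with the boundary value $p$. By~\eqref{Stokes} with $\Psi=\Phi$, and by Green's formula,
\[
(\tilde V,p)=\iint\bigl(\tilde\psi_zf_z+\mu(\Pi\tilde\psi_x)f_x\bigr),\qquad
(Kq,p)=(q,Kp)=\iint\bigl(\tilde\psi_zf_z+\mu\tilde\psi_xf_x\bigr).
\]
Therefore $(\tilde V-Kq,p)=-\mu\iint\fr f_x$. Expand $f$ by Lemma~\ref{L.expansion}(i), with $J=4(2N+1)$. For $j<N$, the function $\partial_x\psi_j[p]$ takes values in $\cP_N$ and is thus orthogonal to $\fr$. In the terms with $N\leq j<J$, we integrate by parts in $x$ to remove all derivatives from $p$. By Step~1 this yields
\[
\tilde V-Kq=\mu^{2N+1}G+R,\qquad\sup_t\|R\|_{H^{-2J-1}(\T)}\lesssim\mu^J,
\]
where $G$ is bounded in $C^\infty$. The function $R$ is also bounded in $C^\infty$, since the other three terms are. Interpolation gives first $\|R\|_{L^2}\lesssim\mu^{J/2}$, and then $R=O(\mu^{J/4})$ in $C^\infty$. This proves the claim.

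\emph{Step 3: Bernoulli's equation.}
We use the completion of a square from~\cite[Lemma~4.3]{DI2}. Let $\tilde u$ and $\tilde W$ be the traces of $\Phi_x$ and $\mu^{-1}\Phi_z$ on $z=\eta$, and write $\fr$ also for its trace. Then $\tilde V=\tilde u+\mu\eta_x\tilde W$ and, by~\eqref{projected}, $q_x=\fr-\tilde W+\eta_x\tilde u$. Hence $(1+\mu\eta_x^2)\tilde W=\eta_x\tilde V-q_x+\fr$, and
\[
\mathcal{B}(\Phi)|_{z=\eta}-\phi_t=\frac{\tilde u^2}2+\frac{\mu\tilde W^2}2+\mu\tilde Wq_x
=\frac{\tilde V^2}2-\frac\mu2\,\frac{(\eta_x\tilde V-q_x)^2-\fr^2}{1+\mu\eta_x^2}.
\]
By Steps 1 and 2, this differs from~\eqref{defB} by $O(\mu^{2N+1})$ in $C^\infty$. Differentiating the Bernoulli equation of the Kakinuma model in $x$ concludes the proof.
\end{proof}

\section{The linearized boundary value problem in time}\label{S.linear}

In this section $J$ is fixed, $Z^\mu$ is given by~\eqref{Zmu}, and $\mu\in[0,\mu_0]$ with $\mu_0$ small. The quantities $H_\ell,u_\ell,W_\ell,K_\ell$ are those of $Z^\mu$. Constants may depend on $J$, but \emph{the powers of $\mu$ in the estimates do not}.

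\subsection{Structure of the linearized operator}
Put $\cD_\ell=\partial_t+u_\ell\partial_x$ for $\ell=1,2$, so that $\cD_\ell^*=-\partial_t-\partial_x(u_\ell\,\cdot\,)$.

\begin{lemma}\label{L.lin}
We have
\[
F_\mu'(Z^\mu)Y=\sum_{\ell=1,2}\rho_\ell\,\cD_\ell^*K_\ell\cD_\ell Y+(aY_x)_x,\qquad a:=1+\mu\sum_{\ell=1,2}\rho_\ell\,\cD_\ell W_\ell.
\]
The functions $u_\ell$ and $a$ are smooth in $(t,x,\mu)$ up to $\mu=0$.
\end{lemma}

\begin{proof}
In the layer $\ell$ we have $(\dot\eta,\dot q)=\sigma_\ell(Y_x,-Y_t)$. Dropping the index, \eqref{shape} gives
\[
\sigma\dot V=-K\cD Y+\mu(WY_x)_x,\qquad\sigma\dot B=u\,\sigma\dot V-\mu W\cD Y_x.
\]
Since $-\cD^*\partial_x=\partial_x\cD$, we obtain
\[
\sigma(\partial_t\dot V+\partial_x\dot B)=\cD^*K\cD Y+\mu\,\partial_x\bigl(\cD(WY_x)-W\cD Y_x\bigr)=\cD^*K\cD Y+\mu\bigl((\cD W)Y_x\bigr)_x.
\]
Summing over $\ell$ gives the formula. The smoothness follows from Lemma~\ref{L.expansion}(ii).
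\end{proof}

To cover Theorem~\ref{T.general}, we add a third term. Choose $\chi\in C^\infty([0,T_1]\times\T)$ which is positive on $\{u_1^\SW=u_2^\SW\}$ and vanishes in a neighborhood of $([0,T]\times\T)\setminus\mathcal{O}$. After multiplying $\chi$ by a small constant, we may assume that the shallow water solution satisfies
\begin{equation}\label{hypchi}
\frac{\rho_1\rho_2(u_2-u_1)^2}{\rho_1H_2+\rho_2H_1}+\chi^2<1\qquad\text{on }[0,T_1]\times\T.
\end{equation}
Under~\eqref{shear} the reader may take $\chi=0$, after decreasing $T_1$. We introduce an auxiliary flat layer of unit depth, with
\[
\rho_0=H_0=1,\qquad K_0=\delta D\coth(\delta D),\qquad\cD_0=\chi\partial_x,
\]
and we define
\begin{equation}\label{defL}
\cL_\mu Y=\sum_{\ell=0}^2\rho_\ell\,\cD_\ell^*K_\ell\cD_\ell Y+(aY_x)_x=F'_\mu(Z^\mu)Y-(\chi K_0(\chi Y_x))_x.
\end{equation}
For $\mu=0$, we replace $K_\ell$ by $H_\ell^{-1}$ and obtain
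\[
\cL_0Y=-(\alpha Y_t+\beta Y_x)_t-(\beta Y_t+\gamma Y_x)_x,
\]
where, with sums over $\ell=1,2$,
\[
\alpha=\sum\frac{\rho_\ell}{H_\ell},\qquad\beta=\sum\frac{\rho_\ell u_\ell}{H_\ell},\qquad\gamma=\sum\frac{\rho_\ell u_\ell^2}{H_\ell}+\chi^2-1.
\]
Condition~\eqref{hypchi} is equivalent to $\beta^2>\alpha\gamma$. Thus $\cL_0$ is strictly hyperbolic.

\subsection{Choice of the final time}

\begin{lemma}\label{L.conjugate}
There are at most countably many $\tau\in(0,T_1)$ for which $\cL_0Y=0$ has a nonzero solution in $H^1_0((0,\tau)\times\T)$.
\end{lemma}

\begin{proof}
Such a solution has Cauchy data in $H^1\times L^2$ at almost every time. The Cauchy problem for $\cL_0$ is well-posed in every Sobolev space. Hence the solution extends to a solution in the separable space
\[
\mathcal{E}=C([0,T_1];H^1(\T))\cap C^1([0,T_1];L^2(\T)).
\]
Suppose that there are uncountably many such $\tau$, and choose for each of them a solution of norm one in $\mathcal{E}$. An uncountable subset of the separable space $\R\times\mathcal{E}$ has a non-isolated point. So there are pairs $(\tau_i,Y_i)\to(\tau,Y)$ of this kind with $\tau_i\neq\tau$.

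The Wronskian
\[
(\alpha Y_t+\beta Y_x,Y_i)-(\alpha\partial_tY_i+\beta\partial_xY_i,Y)
\]
does not depend on $t$, and it vanishes at $t=0$. Evaluating it at $t=\tau$, where $Y=0$, gives $(\alpha Y_t,Y_i)|_{t=\tau}=0$. On the other hand, since $Y_i(\tau_i)=0$,
\[
\frac{Y_i(\tau)}{\tau-\tau_i}=\frac1{\tau-\tau_i}\int_{\tau_i}^\tau\partial_tY_i\dd t\longrightarrow Y_t(\tau)\qquad\text{in }L^2(\T).
\]
Therefore $(\alpha Y_t,Y_t)|_{t=\tau}=0$. Thus $Y$ has zero Cauchy data at $t=\tau$, and $Y=0$. This is a contradiction.
\end{proof}

We fix once and for all a time $T_*\in(T,T_1)$ outside this countable set, and we put $I=(0,T_*)$. This choice does not depend on $J$ or $\mu$.

\subsection{Motion of the eigenvalues}
Let $\cH$ be the space of real $Y\in X^{1,1/2}$ which vanish at $t=0$ and $t=T_*$, with the norm
\[
\|Y\|_\delta^2=\int_I\bigl(|Y_t|_\delta^2+|Y_x|_\delta^2\bigr)\dd t.
\]
The space $\cH$ does not depend on $\delta>0$, and $C_c^\infty(I\times\T)$ is dense in it. The bilinear form of $\cL_\mu$ on $\cH$ is $\fn_\mu-\fg_\mu$, where
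\[
\fn_\mu(Y,Y')=\sum_{\ell=0}^2\rho_\ell\int_I(K_\ell\cD_\ell Y,\cD_\ell Y')\dd t,\qquad\fg_\mu(Y,Y')=\int_I(aY_x,Y'_x)\dd t.
\]
We write $\fn_\mu(Y)$ and $\fg_\mu(Y)$ for the quadratic forms.

Let $v=u_2-u_1$. If $\mu_0$ is small, then $a\geq\frac12$ and $v^2+\chi^2\geq c>0$. We have
\begin{equation}\label{span}
Y_x=\frac{v\,(\cD_2Y-\cD_1Y)+\chi\,\cD_0Y}{v^2+\chi^2},\qquad Y_t=\cD_1Y-u_1Y_x.
\end{equation}
This is where the shear is used. By~\eqref{span} and Lemma~\ref{L.K}(i),
\begin{equation}\label{coercive}
\fn_\mu(Y)\simeq\|Y\|_\delta^2,\qquad\fg_\mu(Y)\simeq\|Y_x\|_{L^2(I\times\T)}^2.
\end{equation}
Define an operator $\mathcal{T}_\mu$ on $\cH$ by $\fn_\mu(\mathcal{T}_\mu Y,Y')=\fg_\mu(Y,Y')$. It is self-adjoint and nonnegative for the scalar product $\fn_\mu$, and the form of $\cL_\mu$ is $\fn_\mu((1-\mathcal{T}_\mu)Y,Y')$. We must therefore keep the spectrum of $\mathcal{T}_\mu$ away from $1$.

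\begin{lemma}\label{L.count}
The operator $\mathcal{T}_\mu$ is compact. Its positive eigenvalues $\kappa_1(\mu)\geq\kappa_2(\mu)\geq\cdots$ are locally Lipschitz functions of $\mu\in(0,\mu_0]$, and $\kappa_j(\mu)\leq\frac14$ for $j>C/\mu$.
\end{lemma}

\begin{proof}
The functions $\sin(\pi nt/T_*)e^{i\xi x}$, with $n\geq1$ and $\xi\in\mathbf{Z}$, are orthogonal for both $\|Y_x\|_{L^2}^2$ and $\|Y\|_\delta^2$. On such a function the ratio of the two forms is
\[
\frac{\xi^2}{\langle\delta\xi\rangle(\pi^2n^2/T_*^2+\xi^2)}.
\]
This tends to zero as $n+|\xi|\to\infty$, which proves compactness. For $R\geq1$, the ratio is $O(1/R)$ unless $|\xi|\leq R/\delta$ and $n\leq R^2/\delta$. Fix $R$ large. By~\eqref{coercive}, $\fg_\mu\leq\frac14\fn_\mu$ on a subspace of codimension $O(\delta^{-2})$, and the min-max principle gives the last assertion. Both forms are smooth in $\mu>0$, and their quotient changes locally by a factor $1+O(|\mu-\mu'|)$. The Lipschitz property also follows from the min-max principle.
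\end{proof}

For $Y\in\cH$, let $\psi^{(\ell)}$ be the flattened stream function of the layer $\ell$ with the boundary value $\cD_\ell Y$, and put
\[
\mathscr{D}_\mu(Y)=\sum_{\ell=0}^2\|\partial_x\psi^{(\ell)}\|_{L^2(I\times S)}^2.
\]
By Lemma~\ref{L.K}(iii) and the boundedness of $\partial_\mu u_\ell$ and $\partial_\mu a$ in $C^\infty$,
\begin{equation}\label{derivforms}
(\partial_\mu\fn_\mu)(Y)\geq c\,\mathscr{D}_\mu(Y)-C\,\fn_\mu(Y),\qquad|(\partial_\mu\fg_\mu)(Y)|\leq C\,\fn_\mu(Y).
\end{equation}
Indeed, the variation of $\cD_\ell$ produces the term $2\rho_\ell\int_I(K_\ell\cD_\ell Y,(\partial_\mu u_\ell)Y_x)\dd t$, which is $O(\|Y\|_\delta^2)$. The next lemma shows that the good term in~\eqref{derivforms} dominates for nearly resonant modes.

\begin{lemma}\label{L.high}
For every $R>0$ there are $\mu_1>0$ and $\varepsilon_0\in(0,\frac12]$ with the following property. If $0<\mu<\mu_1$, $\mathcal{T}_\mu Y=\kappa Y$, $|\kappa-1|<\varepsilon_0$, and $\fn_\mu(Y)=1$, then $\mathscr{D}_\mu(Y)\geq R$.
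\end{lemma}

\begin{proof}
Otherwise there are $\mu_i\to0$, eigenvalues $\lambda_i\to1$, and normalized eigenfunctions $Y_i$ with $\mathscr{D}_{\mu_i}(Y_i)<R$. The normalization bounds $\partial_s\psi^{(\ell)}$ in $L^2(I\times S)$. Hence the stream functions are bounded in $L^2(I;H^1(S))$, and their traces $\cD_\ell Y_i$ are bounded in $L^2(I;H^{1/2}(\T))$. By~\eqref{span}, the sequence $Y_i$ is bounded in $\cH$ for the norm $\|\cdot\|_\delta$ \emph{with $\delta=1$}.

Pass to a subsequence which converges weakly for this norm, with limit $Y\in\cH$. By the compactness shown in the proof of Lemma~\ref{L.count}, applied with $\delta=1$, we have $\partial_xY_i\to Y_x$ strongly in $L^2$. Therefore
\[
\|Y_x\|_{L^2}^2=\lim\fg_{\mu_i}(Y_i)=\lim\lambda_i=1.
\]
Let $\varphi\in C_c^\infty(I\times\T)$. The eigenvalue equation gives
\[
\lambda_i\sum_{\ell=0}^2\rho_\ell\int_I(\cD_\ell Y_i,K_\ell\cD_\ell\varphi)\dd t=\int_I(a\,\partial_xY_i,\varphi_x)\dd t,
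\]
with coefficients evaluated at $\mu_i$. By Lemma~\ref{L.expansion}, $K_\ell\cD_\ell\varphi$ converges uniformly to the value of $H_\ell^{-1}\cD_\ell\varphi$ at $\mu=0$. Passing to the limit, we get $\cL_0Y=0$ with $0\neq Y\in H^1_0(I\times\T)$. This contradicts the choice of $T_*$.
\end{proof}

\begin{lemma}\label{L.monotone}
There are $\mu_1>0$ and $\varepsilon_0\in(0,\frac12]$ such that, for every $j$, we have $\kappa_j'(\mu)\leq-1$ at almost every $\mu\in(0,\mu_1)$ for which $|\kappa_j(\mu)-1|<\varepsilon_0$.
\end{lemma}

\begin{proof}
Let $\mu$ be a point of differentiability of $\kappa=\kappa_j$, with $|\kappa(\mu)-1|<\frac12$. Take $\mu_i\to\mu$ with $\mu_i\neq\mu$, and eigenfunctions $Y_i$ for $\kappa(\mu_i)$ with $\fn_{\mu_i}(Y_i)=1$. A subsequence converges weakly to some $Y$ with $\mathcal{T}_\mu Y=\kappa(\mu)Y$. By compactness, $\fg_\mu(Y)=\lim\fg_{\mu_i}(Y_i)=\kappa(\mu)$, and so $\fn_\mu(Y)=1$. Now
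\[
(\fg_{\mu_i}-\kappa(\mu_i)\fn_{\mu_i})(Y_i,Y)=0=(\fg_\mu-\kappa(\mu)\fn_\mu)(Y_i,Y).
\]
Subtract, divide by $\mu_i-\mu$, and use that the forms are differentiable in norm. In the limit, by~\eqref{derivforms},
\[
\kappa'(\mu)=(\partial_\mu\fg_\mu)(Y)-\kappa(\mu)(\partial_\mu\fn_\mu)(Y)\leq C-c\,\mathscr{D}_\mu(Y).
\]
The constants do not depend on $j$ or $\mu$. It remains to apply Lemma~\ref{L.high} with $R=(C+1)/c$.
\end{proof}

\begin{proposition}\label{P.gap}
Let $d\geq2$. After decreasing $\mu_1$, the open set
\[
\mathcal{R}=\{\mu\in(0,\mu_1)\,;\,|\kappa_j(\mu)-1|<\mu^d\text{ for some }j\}
\]
satisfies $|\mathcal{R}\cap(0,\varepsilon)|\leq C\varepsilon^{d-1}$ for $0<\varepsilon\leq\mu_1$.
\end{proposition}

\begin{proof}
We may assume that $\mu_1^d<\varepsilon_0$. For $\mu\in(\varepsilon/2,\varepsilon)$, only the indices $j\leq C/\varepsilon$ can occur, by Lemma~\ref{L.count}. Fix such an index, and truncate $\kappa_j$ at the levels $1\pm\varepsilon^d$. The truncated function is locally Lipschitz. Its derivative is at most $-1$ almost everywhere on $\{|\kappa_j-1|<\varepsilon^d\}$, and is zero almost everywhere else. Its oscillation is at most $2\varepsilon^d$. Hence this set has measure at most $2\varepsilon^d$, and $|\mathcal{R}\cap(\varepsilon/2,\varepsilon)|\leq C\varepsilon^{d-1}$. We conclude by summing over dyadic intervals.
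\end{proof}

\subsection{Estimates of the inverse}

\begin{proposition}\label{P.inverse}
Let $m\geq3$ be an integer and $\Lambda=(d+1)(m+1)$. For $\mu\in(0,\mu_1)\setminus\mathcal{R}$ and real $f\in X^{m-1,-1/2}$, the equation $\cL_\mu Y=f$ has a unique solution $Y\in\cH$, and
\[
\|Y\|_{X^{m+1,1/2}}\leq C\mu^{-\Lambda}\|f\|_{X^{m-1,-1/2}}.
\]
\end{proposition}

\begin{proof}
Normalize $\|f\|_{X^{m-1,-1/2}}=1$. We give $\cH$ the norm $\|\cdot\|_\delta$ and $\cH'$ the dual norm. By the spectral theorem and~\eqref{coercive}, $\cL_\mu\colon\cH\to\cH'$ is invertible, and its inverse has norm at most $C\mu^{-d}$.

\emph{Derivatives in $x$.}
By~\eqref{norms} and Poincar\'e's inequality in $t$, we have $\|\partial_x^if\|_{\cH'}\lesssim\delta^{-1/2}$ for $i\leq m$. For $i=m$, one derivative is moved onto the test function. By Lemma~\ref{L.K}(ii), the conjugate of $\cL_\mu$ by the translation $x\mapsto x+y$ is a smooth function of $y$ with values in the bounded operators from $\cH$ to $\cH'$. Its derivatives are bounded uniformly in $\mu$. Hence its inverse is smooth in $y$, and the $i$-th derivative of the inverse has norm $O(\mu^{-d(i+1)})$. Differentiating $Y(t,x+y)$ up to $m$ times in $y$ and using~\eqref{norms} again, we find
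\begin{equation}\label{xder}
\|Y\|_{L^2(I;H^{m+3/2})}+\|Y_t\|_{L^2(I;H^{m+1/2})}\lesssim\delta^{-1}\mu^{-d(m+1)}.
\end{equation}

\emph{Derivatives in $t$.}
Put $\mathcal{K}=\rho_1K_1+\rho_2K_2$. Expanding~\eqref{defL}, we can write the equation as
\begin{equation}\label{Ytt}
Y_{tt}=\mathcal{K}^{-1}(\mathcal{S}_1Y_t+\mathcal{S}_0Y-f),
\end{equation}
where $\mathcal{S}_0(t)$ and $\mathcal{S}_1(t)$ are operators acting in $x$. Let $r\in\{-\frac12,\frac12,\frac32,\dots\}$. By Lemma~\ref{L.K}(ii), the operators $K_\ell$ and their time derivatives map $H^{r+1}$ to $H^r$ with uniform bounds. So the same is true of $\mathcal{S}_1\colon H^{r+2}\to H^r$ and $\mathcal{S}_0\colon H^{r+3}\to H^r$. By Lemma~\ref{L.K}(i) and (ii), $\mathcal{K}^{-1}$ and its commutators with $\partial_t$ and $\partial_x$ are uniformly bounded from $\fh'$ to $\fh$. Hence $\mathcal{K}^{-1}$ and its time derivatives map $H^r$ to $H^{r+1}$ with norm $O(\delta^{-1})$.

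For $i=2,\dots,m+1$ in turn, apply $\partial_t^{i-2}$ to~\eqref{Ytt} and use these bounds with $r=m+\frac12-i\geq-\frac12$. Starting from~\eqref{xder}, we obtain
\[
\|\partial_t^iY\|_{L^2(I;H^{m+3/2-i})}\lesssim\delta^{-i}\mu^{-d(m+1)}\leq\mu^{-\Lambda}.
\]
This completes the proof.
\end{proof}

\section{Exact solutions; proofs of the main results}\label{S.proof}

\begin{proof}[Proof of Theorems~\ref{T.shadow}, \ref{T.higher}, and~\ref{T.general}]
It suffices to prove Theorem~\ref{T.general}. Given $k$ and $M$, we choose in this order
\[
m=k+3,\qquad d=M+2,\qquad\Lambda=(d+1)(m+1),\qquad J=2\Lambda+M.
\]
Let $Z^\mu$ be the formal solution~\eqref{Zmu} for this $J$, and let $\mathcal{R}$ be the set of Proposition~\ref{P.gap}. Put
\[
\mathcal{G}=\{\delta\in(0,\delta_0)\,;\,\delta^2\notin\mathcal{R}\},
\]
where $\delta_0\leq\sqrt{\mu_1}$ will be taken small. Since $\mathrm{d}\delta=\mathrm{d}\mu/(2\sqrt\mu)$, a dyadic decomposition gives $|(0,\varepsilon)\setminus\mathcal{G}|\lesssim\varepsilon^{2d-3}$. This implies~\eqref{measure}.

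Let $\delta\in\mathcal{G}$. If $Y\in X^{m+1,1/2}$, then $Y_t,Y_x\in X^{m,1/2}$. By Lemma~\ref{L.analytic}, the map $Y\mapsto F_\mu(Z^\mu+Y)$ is holomorphic and bounded from a ball of $X^{m+1,1/2}$ to $X^{m-1,-1/2}$, with a radius and a bound independent of $\mu$. Put
\[
\mathcal{N}(Y)=F_\mu(Z^\mu+Y)-F_\mu(Z^\mu)-F_\mu'(Z^\mu)Y.
\]
By Cauchy's estimates, on a smaller fixed ball,
\begin{equation}\label{quadratic}
\|\mathcal{N}(Y)-\mathcal{N}(Y')\|_{X^{m-1,-1/2}}\leq C\bigl(\|Y\|_{X^{m+1,1/2}}+\|Y'\|_{X^{m+1,1/2}}\bigr)\|Y-Y'\|_{X^{m+1,1/2}}.
\end{equation}

Consider the map
\[
Y\longmapsto-\cL_\mu^{-1}\bigl(F_\mu(Z^\mu)+\mathcal{N}(Y)\bigr)
\]
on $\cH\cap X^{m+1,1/2}$. By Propositions~\ref{P.formal} and~\ref{P.inverse}, the image of $0$ has norm at most $C_1\mu^{J-\Lambda}$ in $X^{m+1,1/2}$. By~\eqref{quadratic}, the Lipschitz constant of the map on the ball of radius $2C_1\mu^{J-\Lambda}$ is at most $C\mu^{J-2\Lambda}=C\mu^M$. If $\delta_0$ is small, the map is therefore a contraction of this ball. Its fixed point satisfies
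\begin{equation}\label{Ysmall}
\|Y\|_{X^{m+1,1/2}}\leq C\mu^{M},\qquad Y|_{t=0}=0.
\end{equation}

Put $Z^\IW=Z^\mu+Y$ and $\fp=-\chi K_0(\chi Y_x)$. By~\eqref{defL}, the fixed point equation reads
\[
F_\mu(Z^\IW)+\fp_x=0\qquad\text{in }I\times\T,
\]
which is~\eqref{scalar}. For $t\leq T$, the support of $\fp$ lies in $\mathcal{O}$. In particular, $\fp=0$ on $[0,T]\times\T$ when $\mathcal{O}=\emptyset$.

The spaces $X^{m+1,1/2}$ and $X^{m,-1/2}$ embed in $C^{k+1}$ and $C^k$, respectively. Hence~\eqref{Ysmall} gives
\begin{equation}\label{final}
\|Z^\IW-Z^\mu\|_{C^{k+1}}+\|\fp\|_{C^k}\leq C\mu^M\leq C\delta^M.
\end{equation}
By the proof of Lemma~\ref{L.analytic}, the flattening maps, the stream functions, and their $(x,s)$-gradients belong to $H^m(I\times S)\subset C^{k+1}$. Thus the velocity fields are of class $C^k$, and we have a classical solution of~\eqref{full}--\eqref{flux}.

The functions $Z_j$ have zero Cauchy data and $Y|_{t=0}=0$, so~\eqref{data} follows from~\eqref{final}. Estimate~\eqref{errSW} follows from~\eqref{final} and $Z^\mu-Z^\SW=O(\mu)$. Estimate~\eqref{errK} follows from~\eqref{final} and the second assertion of Proposition~\ref{P.formal}. The statement on the Kakinuma model is Proposition~\ref{P.Kakinuma}.
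\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.flat}]
By~\eqref{measure}, for every small $\delta$ there is $\delta'\in\mathcal{G}\cap[\delta-2C\delta^M,\delta]$. Let $Z'$ be the solution constructed above for the parameter $\delta'$, and put
\[
\lambda=\delta'/\delta,\qquad Z(t,x)=\lambda^{-1}Z'(\lambda t,\lambda x).
\]
The stream functions are transformed by the same dilation of $(t,x)$. Since the bottom is flat and $Q$ is constant, $Z$ solves the full model with the parameter $\delta$. It has period $2\pi/\lambda$ and is defined on $[0,T/\lambda]\supset[0,T]$. The formal solution $Z^\mu$ is smooth in $(t,x)$ and polynomial in $\mu$. Hence~\eqref{final} shows that $\nabla_{t,x}Z-\nabla_{t,x}Z^\mu=O(\delta^{M-1})$ in $C^k$ on every compact subset of $[0,T]\times\R$. The conclusion follows from Proposition~\ref{P.formal}.
\end{proof}

\end{document}
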